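\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cX}{\mathcal X}
\newcommand{\dd}{\mathsf d}
\newcommand{\Cp}{\mathrm{Cap}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}

\title{The near-critical infinite cluster is a branching interlacement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
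We show that the branching interlacement describes the infinite cluster $\cC_\infty$ of high-dimensional Bernoulli percolation as $p$ decreases to $p_c$. First, the probability that $\cC_\infty$ avoids a finite set $K$ is $\exp(-\theta(p)\Cp(K))+o(1)$, uniformly over all finite sets, where $\Cp$ is the capacity attached to critical percolation. The formula stays exact at exponential scale for a range of very unlikely events. Second, at scale $(p-p_c)^{-1/(d-4)}$ the infinite cluster converges to the continuum branching interlacement, both as a measure and as a closed set. In particular the rescaled distance from the origin to $\cC_\infty$ converges to a Weibull law of index $d-4$.

\medskip
MSC 2020 \textit{subject classifications.} 60K35, 60J80, 60J68, 82B43
\end{abstract}

\section{Introduction}

Sznitman's random interlacement \cite{Sz} owes much of its importance to being a limit: it is the local picture left by a random walk on a large torus. Zhu \cite{Z} constructed the corresponding object for critical branching random walks in dimension $d\ge5$. It is a Poisson cloud of infinite tree-indexed walks, whose union $\cI^u$ is characterized by the \emph{vacancy formula}
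\begin{equation}\label{eq:BI}
\P(\cI^u\cap K=\varnothing)=\exp(-u\,\mathrm{BCap}(K)),\qquad K\subset\Z^d\text{ finite},
\end{equation}
where $\mathrm{BCap}$ is the branching capacity. Procaccia and Zhang \cite{PZ} and Vanhaelewyn \cite{V} determined how its trajectories connect to each other, and Schapira \cite{Sch} proved that its vacant set has a phase transition. To our knowledge, the model has so far only been obtained as a limit of branching random walks.

A main reason to study critical branching random walks is that they are the mean-field model for critical percolation. For a \emph{single} critical cluster this correspondence is well developed. Following the programme of Hara and Slade \cite{HS}, Blanc-Renaudie and Hutchcroft \cite{BH} proved that a large critical cluster converges to super-Brownian motion. Asselah, Schapira and Sousi found the analogue of the branching capacity.

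\begin{theorem}[Asselah, Schapira and Sousi \cite{ASS2}]
Consider bond percolation on $\Z^d$, $d\ge11$. For every finite $K\subset\Z^d$, the following limit exists:
\[
\Cp(K)=\lim_{\|z\|\to\infty}\frac{\P_{p_c}(z\lr K)}{\P_{p_c}(z\lr0)} .
\]
\end{theorem}

In this article we identify the object which corresponds to the \emph{whole} interlacement. It is the infinite cluster just above the critical point, and the level $u$ is its density.

\subsection{Statement of results}

We consider nearest-neighbour bond percolation on $\Z^d$. Let $\cC_\infty$ be the set of vertices connected to infinity, $\theta(p)=\P_p(0\in\cC_\infty)$ and $\varepsilon=p-p_c$. Our first result is the analogue of \eqref{eq:BI}.

\begin{theorem}\label{thm:vac}
Let $d\ge11$.
\begin{itemize}
\item[(i)] With the supremum taken over all finite subsets of $\Z^d$,
\[
\lim_{p\downarrow p_c}\ \sup_K\Big|\P_p(\cC_\infty\cap K=\varnothing)-\exp\big(-\theta(p)\Cp(K)\big)\Big|=0 .
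\]
\item[(ii)] If $K=K_p$ is finite and nonempty, and $\Cp(K)=o(\varepsilon^{-(d-4)/4})$ as $p\downarrow p_c$, then
\[
-\log\P_p(\cC_\infty\cap K=\varnothing)=(1+o(1))\,\theta(p)\Cp(K).
\]
\item[(iii)] For every $p>p_c$ and every finite $K$, $\ \P_p(\cC_\infty\cap K=\varnothing)\le\exp(-\varepsilon\Cp(K))$.
\end{itemize}
\end{theorem}

The quantity $\exp(-u\Cp(K))$ is the probability that $K$ is avoided by a Poisson cloud of incipient infinite clusters with intensity $u$. So (i) says that $\cC_\infty$ is asymptotically an interlacement already on the lattice, with no assumption on the size or shape of the test set. Since $\theta(p)\asymp\varepsilon$ and $d>8$, part (ii) covers probabilities which are stretched exponentially small in $1/\varepsilon$. Finally $\Cp\gtrsim\mathrm{BCap}$ (see Section \ref{sec:cap}), so by (iii) the infinite cluster hits every finite set at least as often as $\cI^{c\varepsilon}$ does.

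Our second result identifies the scaling limit. The \emph{continuum branching interlacement} is a random measure $\cX$ on $\R^d$, together with its support $\cI$. It is defined in Section \ref{sec:cont}, and satisfies \eqref{eq:BI} with $u=1$ and the Brownian snake capacity $\mathrm{SCap}$ in place of $\mathrm{BCap}$.

\begin{theorem}\label{thm:lim}
Let $d\ge11$ be such that the asymptotics \textup{(K)} of Section \ref{sec:known} hold, which by \cite{BH} is the case in high dimension. There is a constant $\beta>0$ such that, with $r=(\beta\theta(p))^{-1/(d-4)}$,
\[
\Big(\beta r^{-4}\sum_{x\in\cC_\infty}\delta_{x/r},\ r^{-1}\cC_\infty\Big)\ \longrightarrow\ (\cX,\cI)\qquad\text{as }p\downarrow p_c,
\]
in law for the product of the vague topology and the Fell topology.
\end{theorem}

\begin{corollary}\label{cor}
In the setting of Theorem \ref{thm:lim}, let $U_t$ be the open Euclidean ball of radius $t$ centered at $0$, and $\mathsf c=\beta\,\mathrm{SCap}(U_1)\in(0,\infty)$. Then $\Cp(U_R\cap\Z^d)\sim\mathsf cR^{d-4}$ as $R\to\infty$. Moreover, as $p\downarrow p_c$,
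\begin{align*}
\P_p\big(\theta(p)^{1/(d-4)}\,\mathrm{dist}(0,\cC_\infty)\ge t\big)&\longrightarrow\exp(-\mathsf c\,t^{d-4})&&\text{for every }t>0,\\
-\log\P_p(\cC_\infty\cap U_R=\varnothing)&\sim\mathsf c\,\theta(p)R^{d-4}&&\text{if }1\ll R\ll\varepsilon^{-1/4}.
\end{align*}
\end{corollary}

Theorem \ref{thm:vac} does not use \cite{BH}. We expect (ii) to remain true up to the correlation length, that is for $\Cp(K)=o(\varepsilon^{-(d-4)/2})$, and all the results to hold for spread-out models when $d>6$. We do not prove this, and our arguments use $d>8$.

\subsection{Sketch of proof}

\subsubsection{Heuristics for Theorem \ref{thm:vac}}

Part (iii) is a version for sets of the argument of Duminil-Copin and Tassion \cite{DT}, and (i) follows from (ii) and (iii).

The difficulty in (ii) is that the clusters of an arbitrary set $K$ interact strongly near $K$. We never estimate this interaction. We explore these clusters up to an intrinsic distance $j$ of order $\delta/\varepsilon$. The capacity of the $j$-th sphere, computed in the complement of the explored region, is a martingale at $p_c$. It starts at $\Cp(K)$, and for small $\delta$ it hardly moves at scale $1/\varepsilon$. By then the sphere has become sparse: it consists of bounded clumps which barely interact. For a bounded clump, the formula reduces to the existence of the incipient infinite cluster.

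It remains to see that the clumps reach infinity independently. One direction is Harris' inequality. For the other, we replace infinity by a sparse set of green vertices to be reached in $O(1/\varepsilon)$ steps, and use an argument of Janson type. The replacement is justified by showing that the clusters of $K$ stay small even under the unlikely conditioning $K\nlr\infty$.

\subsubsection{Heuristics for Theorem \ref{thm:lim}}

A ball of radius $r$ contains about $\theta(p)r^d$ points of $\cC_\infty$, and these are grouped in pieces of about $r^4$ points. The number of pieces is therefore of order one when $\theta(p)r^{d-4}\asymp1$. Applying Theorem \ref{thm:vac}(i) to a random set $K$ expresses the Laplace functional of $\cC_\infty$ through a single incipient infinite cluster, whose moments follow from \cite{BH}. To pass from measures to sets, we show that $\cC_\infty$ cannot visit a ball without leaving a mass of order $r^4$ nearby.

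\subsection{Structure of the article}

Section \ref{sec:def} collects notation and known results, and introduces the capacities and the continuum model. Section \ref{sec:vac} proves Theorem \ref{thm:vac}. Section \ref{sec:lim} uses it to prove Theorem \ref{thm:lim} and Corollary \ref{cor}.

\section{Definitions, notations and known results}\label{sec:def}

\subsection{Notations and useful results}

The constants $c,C$, and those implicit in $\lesssim$ and $\asymp$, depend only on $d$ unless stated otherwise. Other dependences are shown as indices. Let $\langle x\rangle=1+\|x\|$ and $G(x)=\langle x\rangle^{4-d}$. We use the standard bound $\langle\cdot\rangle^{a-d}*\langle\cdot\rangle^{b-d}\lesssim\langle\cdot\rangle^{a+b-d}$, for $a,b>0$ with $a+b<d$, and two other elementary facts. If $0\le u\le1$ has sum $V\ge1$ and $0<a<d$, then splitting at distance $V^{1/d}$ gives
\begin{equation}\label{eq:HLS}
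\sum_{x,y}u(x)u(y)\langle x-y\rangle^{a-d}\lesssim V^{1+a/d}.
\end{equation}
If $f(w)=O(\langle w\rangle^{4-2d})$ and $F(x)\sim c\|x\|^{2-d}$, then
\begin{equation}\label{eq:far}
\lim_{\|z\|\to\infty}\frac{F*f(z)}{F(z)}=\sum_wf(w).
\end{equation}

The union of the clusters meeting $K$ is $\cC(K)$. A \emph{ray} is an infinite open self-avoiding path, and ``off $D$'' means ``in the graph $\Z^d\setminus D$''. We write $E\circ F$ for disjoint occurrence, and use the Harris and BK inequalities and Russo's formula freely. Let $\dd$ be the graph distance in the open subgraph, and
\[
B_j(K)=\{x:\dd(x,K)\le j\},\qquad A_j(K)=\{x:\dd(x,K)=j\},\qquad B_{-1}(K)=\varnothing .
\]
Let $\cF_j$ be generated by $B_{j-1}(K)$ and the states of the edges touching it. It determines $A_j(K)$. Given $\cF_j$, the configuration off $B_{j-1}(K)$ is a Bernoulli percolation, and for finite $K$,
\begin{equation}\label{eq:markov}
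\{K\lr\infty\}=\{A_j(K)\lr\infty\text{ off }B_{j-1}(K)\}.
\end{equation}

Suppose that, whenever an event $E$ occurs, there is a set of at most $n$ open edges such that $E$ still occurs if any other edges are closed. Thinning the configuration shows that
\begin{equation}\label{eq:thin}
\P_p(E)\le(p/p')^n\,\P_{p'}(E),\qquad p'\le p .
\end{equation}
This applies for instance to $\{x\in B_n(K)\}$ and to $\{A_n(x)\ne\varnothing\}$.

\subsection{High-dimensional percolation}\label{sec:known}

Let $\tau(x)=\P_{p_c}(0\lr x)$. The following results hold for $d\ge11$.
\begin{itemize}
\item[(P1)] \cite{Ha,FH} $\tau(x)\sim c\|x\|^{2-d}$ as $\|x\|\to\infty$.
\item[(P2)] \cite{BA} $\theta(p_c)=0$ and $\theta(p)\asymp p-p_c$.
\item[(P3)] \cite{KN} $\P_{p_c}(A_n(x)\ne\varnothing)\lesssim1/n$, uniformly for percolation on any subgraph of $\Z^d$.
\item[(P4)] \cite{CCHS} For every event $E$ depending on finitely many edges, the limits of $\P_q(E\mid0\lr\infty)$ as $q\downarrow p_c$ and of $\P_{p_c}(E\mid0\lr z)$ as $\|z\|\to\infty$ exist and are equal. The limit law is the incipient infinite cluster.
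\item[(P5)] \cite{CHS,HMS} For $p_c/2\le q\le p_c$ and $s\ge1$, $\ \P_q(0\lr U_s^c)\lesssim s^{-2}\exp(-cs\sqrt{p_c-q})$.
\end{itemize}
We also recall that $\P_q(0\lr x)$ is continuous in $q$, and that $\theta$ is continuous above $p_c$ \cite{AKN}.

Let $g(x)=c_d\|x\|^{2-d}$ be the Green's function of $-\Delta$ on $\R^d$. Let $g_*$ be the lattice Green's function, normalized so that $g_*\sim g$. For $k\ge2$, set
\[
S_k(x_1,\dots,x_k)=\sum_T\sum_\Phi\prod_{\{a,a'\}\in E(T)}g_*(\Phi(a)-\Phi(a')).
\]
Here $T$ runs over the trees with $k$ labelled leaves and all other vertices of degree $3$, and $\Phi$ over the maps $V(T)\to\Z^d$ sending leaf $i$ to $x_i$. The tree-graph inequality \cite{AN} and (P1) give $\P_{p_c}(x_1\lr\cdots\lr x_k)\le C_kS_k$. The next statement is proved in \cite{BH} under the usual conditions for the convergence of the lace expansion. We use it only in Section \ref{sec:lim}.
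\begin{itemize}
\item[(K)] There are $\alpha,b>0$ such that for each $k\ge2$, as $\min_{i\ne j}\|x_i-x_j\|\to\infty$,
\[
\P_{p_c}(x_1\lr\cdots\lr x_k)=(1+o(1))\,\alpha\,b^{k-2}S_k(x_1,\dots,x_k).
\]
\end{itemize}

We will often colour vertices \emph{green with intensity} $h$, that is independently with probability $1-e^{-h}$. The following lemma uses the thin level argument of \cite{KN}.

\begin{lemma}\label{lem:green}
Let $k,\ell\ge1$ be integers, $n=(k+2)\ell$, $t>0$ and $p_c\le p\le p_c+1/\ell$. On any subgraph of $\Z^d$,
\[
\P_p\big(A_n(x)\ne\varnothing,\ B_n(x)\text{ has no green vertex}\big)\lesssim\ell^{-1}\big(t/k+e^{-ht\ell^2}\big).
\]
\end{lemma}

\begin{proof}
By (P3) and \eqref{eq:thin}, $\P_p(A_\ell(x)\neq\varnothing)\lesssim1/\ell$ on any subgraph. The case $|B_n(x)|>t\ell^2$ thus gives the second term. Otherwise some level $i\in[\ell,(k+1)\ell]$ satisfies $0<|A_i(x)|\le t\ell/k$. Such a level exists with probability $\lesssim1/\ell$. Condition on $\cF_i$ at the first one. One of its vertices must reach distance $\ell$ off $B_{i-1}(x)$, which has probability $\lesssim t/k$.
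\end{proof}

\subsection{Capacities}\label{sec:cap}

Let $\tau^{(k)}(x)=\P_{p_c}(0\lr x,\ |\cC(0)|\ge k/2)$ and $\Delta_k=\tau^{(k)}*\tau$. Then $\Delta_k\lesssim G$, and $\Delta_k\to0$ pointwise as $k\to\infty$, by dominated convergence.

\begin{lemma}\label{lem:two}
For $x,y\in\Z^d$ and $k\ge0$, both
\[
\limsup_{q\downarrow p_c}\frac{\P_q(x,y\in\cC_\infty,\ \dd(x,y)\ge k)}{\theta(q)}\quad\text{and}\quad
\limsup_{\|z\|\to\infty}\frac{\P_{p_c}(x,y\in\cC(z),\ \dd(x,y)\ge k)}{\tau(z)}
\]
are at most $C\Delta_k(x-y)$.
\end{lemma}

\begin{proof}
Let $\ell=\lfloor1/(q-p_c)\rfloor$. If $x,y\in\cC_\infty$ and $\dd(x,y)>2\ell$, then $A_\ell(x)\ne\varnothing$ and $y$ reaches distance $\ell$ off $B_\ell(x)$. This has probability $\lesssim\ell^{-2}=o(\theta(q))$. Otherwise take a geodesic from $x$ to $y$, and the last vertex $w$ of it visited by a ray from $x$. We get three edge-disjoint paths, from $w$ to $x$, to $y$ and to infinity. The first two have length at most $2\ell$, and one of them has length at least $k/2$. The first bound follows from BK and \eqref{eq:thin}. For the second, use the same decomposition with a path to $z$ in place of the ray, and \eqref{eq:far}.
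\end{proof}

\begin{lemma}\label{lem:cap}
For disjoint finite sets $A,D$, the limit
\[
\Cp(A\mid D)=\lim_{q\downarrow p_c}\theta(q)^{-1}\,\P_q(A\lr\infty\text{ off }D)
\]
exists, and $\Cp(K\mid\varnothing)=\Cp(K)$.
\end{lemma}

\begin{proof}
Let $A=\{a_1,\dots,a_s\}$, and let $F$ be the event that all edges touching $D$ are closed. Then
\[
\P_q(F)\,\P_q(A\lr\infty\text{ off }D)=\sum_i\P_q(F,\ a_i\lr\infty,\ a_j\nlr\infty\text{ for all }j<i).
\]
By Lemma \ref{lem:two}, replacing $\{a_j\nlr\infty\}$ by the local event $\{\dd(a_i,a_j)\ge k\}$ creates an error which, divided by $\theta(q)$, vanishes as $q\downarrow p_c$ and then $k\to\infty$. We conclude by (P4). The same computation at $p_c$ with $z$ in place of infinity gives the same limit, by (P1) and (P4).
\end{proof}

As a limit of normalized hitting probabilities, $\Cp(\,\cdot\mid D)$ is nondecreasing and submodular. It vanishes on $\varnothing$ and is at most $1$ on singletons.

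Let $F$ be a function of a subset of $\Z^d$ which depends on finitely many sites, with $F(\varnothing)=0$. It is a linear combination of hitting indicators, so Lemma \ref{lem:cap} allows us to define
\begin{equation}\label{eq:nu}
\nu[F(\cC)]=\lim_{q\downarrow p_c}\frac{\E_q[F(\cC_\infty)]}{\theta(q)}=\lim_{\|z\|\to\infty}\frac{\E_{p_c}[F(\cC(z))]}{\tau(z)} .
\end{equation}
This is the intensity measure of the interlacement of incipient infinite clusters. We have $\nu(\cC\cap K\ne\varnothing)=\Cp(K)$ and $\nu(x\in\cC)=1$. Lemma \ref{lem:two} gives $\nu(x,y\in\cC)\lesssim G(x-y)$. By Cauchy--Schwarz, for every probability measure $\mu$ on $K$,
\begin{equation}\label{eq:riesz}
\Cp(K)\gtrsim\Big(\sum_{x,y}\mu(x)\mu(y)G(x-y)\Big)^{-1}.
\end{equation}
The supremum of the right-hand side over $\mu$ is comparable to $\mathrm{BCap}(K)$, for simple random walk steps and an offspring law with a third moment \cite{ASS1}. Hence $\Cp\gtrsim\mathrm{BCap}$.

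\subsection{The continuum branching interlacement}\label{sec:cont}

Let $\mathbb N_x$ be the excursion measure of the Brownian snake started from $x\in\R^d$, and $X$ its total occupation measure \cite{LG}. Throughout, $\varphi$ is a nonnegative continuous function with compact support. We normalize so that $v_\varphi(x)=\mathbb N_x[1-e^{-X(\varphi)}]$ solves $v+g*v^2=g*\varphi$, and set
\[
\Psi(\varphi)=\int(\varphi-v_\varphi^2)=\lim_{\|x\|\to\infty}\frac{v_\varphi(x)}{g(x)} .
\]

\begin{definition}
The \textbf{continuum branching interlacement} is the random measure $\cX$ with $\E[e^{-\cX(\varphi)}]=e^{-\Psi(\varphi)}$. Its support is denoted by $\cI$.
\end{definition}

Thus $\cX$ is the limit, as $\|x\|\to\infty$, of the occupation measure of a Poisson cloud of snakes with intensity $\mathbb N_x/g(x)$. If $U=\{\varphi>0\}$, then
\[
\P(\cI\cap U=\varnothing)=e^{-\mathrm{SCap}(U)},\qquad\text{where }\ \mathrm{SCap}(U)=\lim_{\lambda\to\infty}\Psi(\lambda\varphi).
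\]
This limit is finite. Indeed, let $0\le\chi\le1$ be smooth, compactly supported and equal to $1$ near $\overline U$. Then $\Psi(\lambda\varphi)\le\int v_{\lambda\varphi}|\Delta\chi|$, and $v_{\lambda\varphi}(x)\le\mathbb N_x(X(U)>0)$ is locally bounded outside $\overline U$ \cite{LG}. The scaling relation $\Psi(t^{-4}\varphi(\cdot/t))=t^{d-4}\Psi(\varphi)$ gives $\mathrm{SCap}(U_t)=t^{d-4}\mathrm{SCap}(U_1)$. Up to normalization, $\mathrm{SCap}$ is the Brownian snake capacity, which Bai, Delmas and Hu \cite{BDH} identified as the scaling limit of $\mathrm{BCap}$. In view of \eqref{eq:BI}, this explains the name.

Let $v_1=g*\varphi$ and $\psi_1=\int\varphi$. For $k\ge2$, let
\[
v_k=g*\sum_{i=1}^{k-1}v_iv_{k-i},\qquad\psi_k=\int\sum_{i=1}^{k-1}v_iv_{k-i}.
\]
These are sums over the at most $4^k$ planar binary trees with $k$ leaves. Since $g*\langle\cdot\rangle^{4-2d}\lesssim\langle\cdot\rangle^{2-d}$, we have $v_k\le C_\varphi^k\langle\cdot\rangle^{2-d}$ and $\psi_k\le C_\varphi^k$. As $\mathbb N_x[X(\varphi)^k]=k!\,v_k(x)$, it follows that for small $\lambda$,
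\begin{equation}\label{eq:series}
\Psi(\lambda\varphi)=\sum_{k\ge1}(-1)^{k-1}\lambda^k\psi_k .
\end{equation}
Finally, $\Psi(\lambda\varphi)$ is analytic on $\{\mathrm{Re}\,\lambda>0\}$, because $v_{\lambda\varphi}(x)$ is analytic there and bounded by $|\lambda|v_1(x)$.

\section{The vacancy formula}\label{sec:vac}

In this section we prove Theorem \ref{thm:vac}. We write
\[
c_p(A\mid D)=-\log\P_p(A\nlr\infty\text{ off }D),\qquad c_p(K)=c_p(K\mid\varnothing).
\]

\subsection{A bound valid for every set}

\begin{proof}[Proof of Theorem \ref{thm:vac}(iii)]
For a finite set $S\supset K$, let $\phi_q(S)=\sum_{xy}\P_q(K\lr x\text{ in }S)$, where the sum is over the edges with $x\in S$ and $y\notin S$. Cutting a ray at its first exit from $S$, BK gives $\P_q(K\lr\infty)\le\phi_q(S)\theta(q)$. Letting $q\downarrow p_c$, we find that $\Cp(K)\le\phi_{p_c}(S)\le\phi_q(S)$ for all $q\ge p_c$.

Let $\Lambda\supset K$ be a box, $f(q)=\P_q(K\nlr\Lambda^c)$ and $\mathcal S=\{x:x\nlr\Lambda^c\}$. The event $\{\mathcal S=S\}$ does not depend on the edges inside $S$. On this event, if $K\subset S$, an edge $xy$ leaving $S$ is pivotal as soon as $K\lr x$ in $S$. By Russo's formula, for $q\ge p_c$,
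\[
-f'(q)\ge\sum_{S\supset K}\P_q(\mathcal S=S)\,\phi_q(S)\ge f(q)\Cp(K).
\]
Integrate from $p_c$ to $p$, and let $\Lambda$ increase to $\Z^d$.
\end{proof}

\subsection{Exploration from a set}

Fix a finite nonempty set $K$, and write $\kappa=\Cp(K)\ge1$, $B_j=B_j(K)$ and $A_j=A_j(K)$.

\subsubsection{Volume of the balls}

The size of $B_n$ is governed by the capacity of $K$ rather than by its cardinality. The proof uses the splitting trick of Aizenman and Newman \cite{AN}.

\begin{lemma}\label{lem:vol}
For all $n\ge1$, $\ \E_{p_c}|B_n|\lesssim n\kappa+\kappa^{d/(d-4)}$.
\end{lemma}

\begin{proof}
Let $\pi(y)=\nu(y\in\cC,\ \cC\cap K\ne\varnothing)\in[0,1]$. For finite $Y$, Cauchy--Schwarz and \eqref{eq:HLS} give
\[
\Big(\sum_{y\in Y}\pi(y)\Big)^2\le\kappa\,\nu\big[|\cC\cap Y|^2\big]\lesssim\kappa|Y|^{1+4/d}.
\]
Hence $|\{\pi>1/4\}|\lesssim\kappa^{d/(d-4)}$.

Let $u(z)=\P_{p_c}(z\in B_n)$ and $V=\sum_zu(z)$. Fix $v\in\Z^d$, depending only on $d$, with $\tau*\tau*\tau(v)\le1/4$. Consider the events
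\[
F_z=\{z\in B_n,\ K\nlr\infty,\ z+v\lr\infty\}.
\]
Condition on the cluster of $z$ being a given finite graph $W$ in which $z\in B_n$. Then $F_z$ occurs if $z+v\lr\infty$ off $W$ and $K\setminus W\nlr\infty$ off $W$. By BK, this has probability at least
\[
\P_q(z+v\lr\infty,\ K\nlr\infty)-\theta(q)\sum_{x\in W}\P_q(z+v\lr x).
\]
Also by BK, $\P_{p_c}(z\in B_n,\ z\lr x)\le\sum_wu(w)\tau(z-w)\tau(x-w)$. Fatou's lemma now gives
\begin{equation}\label{eq:vol1}
\liminf_{q\downarrow p_c}\sum_z\frac{\P_q(F_z)}{\theta(q)}\ge\sum_zu(z)\big(1-\pi(z+v)\big)-V\,\tau*\tau*\tau(v)\ge\frac V2-C\kappa^{d/(d-4)}.
\end{equation}

On $F_z$, open one by one the edges of a fixed lattice path of length $s=\|v\|_1$ from $z$ to $z+v$, and stop as soon as $K\lr\infty$. The last edge opened is pivotal for $\{K\lr\infty\}$ and touches $B_{n+s}$. At most $s$ edges were changed, so $\sum_z\P_q(F_z)$ is at most a constant times the expected number of open pivotal edges touching $B_{n+s}$. On $\{K\lr\infty\}$ there is a ray whose $i$-th vertex lies in $A_i$ for all $i$. It contains all these edges, so there are at most $n+s+1$ of them. Thus $\sum_z\P_q(F_z)\lesssim n\P_q(K\lr\infty)$, and we conclude with \eqref{eq:vol1}.
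\end{proof}

From now on $p\downarrow p_c$, we write $\theta=\theta(p)$, and $K=K_p$ satisfies $\kappa=o(\varepsilon^{-(d-4)/4})$. All other parameters are fixed in this limit. Let $0<\delta\le L$ and $\lfloor\delta/\varepsilon\rfloor\le n\le L/\varepsilon$. By Lemma \ref{lem:vol} and \eqref{eq:thin}, for $\varepsilon$ small enough,
\begin{equation}\label{eq:V}
V_n:=\E_p|B_n|\le C_L\,n\kappa,\qquad\text{and hence}\qquad\varepsilon^2V_n^{8/d}\to0 .
\end{equation}
Let $\tau_n(x)=\P_p(\dd(0,x)\le n)$. By \eqref{eq:thin}, $\tau_n\le C_L\tau$.

\subsubsection{Sparsity of the spheres}

We call a probability measure $\Q$ \emph{decreasing} if it has a nonincreasing density with respect to $\P_p$. By Harris' inequality, it gives increasing events no more mass than $\P_p$ does. The same holds conditionally on $\cF_j$.

\begin{lemma}\label{lem:energy}
Let $m=\lfloor\delta/\varepsilon\rfloor\le n\le L/\varepsilon$ and $0\le w\le G$. Uniformly over decreasing measures $\Q$,
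\[
\E_\Q\Big[\sum_{a\in B_n\setminus B_m}\ \sum_{b\in B_n}w(a-b)\Big]\le\E_\Q|B_n|\cdot\sum_xw(x)\,\tau_n*\tau_n(x)+o(\kappa/\varepsilon).
\]
\end{lemma}

\begin{proof}
Take a breadth-first spanning forest of $B_n$ whose roots are the points of $K$. Suppose first that $a$ and $b$ are in the same tree, with last common ancestor $y\in A_i$. Then $y$ is joined to $a$ and $b$ off $B_{i-1}$ by edge-disjoint paths of length at most $n$. Given $\cF_i$, this has $\Q$-probability at most $\tau_n(a-y)\tau_n(b-y)$. Summing over $i,y,a,b$ gives the first term.

Otherwise $a$ and $b$ are joined to $K$ by disjoint paths of length at most $n$, and the path to $a$ is longer than $m$. This event is increasing, so we may bound its probability under $\P_p$. Let $u(x)=\P_p(x\in B_n)$. A self-avoiding path longer than $m$ can be cut in three pieces in at least $m^2/2$ ways. By BK, the path to $a$ therefore exists with probability at most $2m^{-2}\,u*\tau_n*\tau_n(a)$. Using BK again, $d>8$ and \eqref{eq:HLS}, these pairs contribute at most
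\[
C_Lm^{-2}\sum_{x,b}u(x)u(b)\langle x-b\rangle^{8-d}\le C_Lm^{-2}V_n^{1+8/d}.
\]
This is $o(\kappa/\varepsilon)$ by \eqref{eq:V}.
\end{proof}

For an integer $R\ge1$, let $w_R(x)=\min(1,\|x\|_1/R)\,G(x)$ and $\sigma(R)=\sum_xw_R(x)G(x)$. As $d>8$, $\sigma(R)\to0$ when $R\to\infty$. For disjoint finite sets $A,D$, let
\[
\cE_R(A\mid D)=\sum_{a\in A}\ \sum_{b\in A\cup D}w_R(a-b).
\]
Let $\delta\le1/2$ and $m=\lfloor\delta/\varepsilon\rfloor$. Applying \eqref{eq:V} and Lemma \ref{lem:energy} with $n=2m$ and $L=1$, we get for decreasing $\Q$ and small $\varepsilon$,
\begin{equation}\label{eq:avg}
\frac1m\sum_{j=m+1}^{2m}\E_\Q|A_j|\lesssim\kappa,\qquad
\frac1m\sum_{j=m+1}^{2m}\E_\Q\big[\cE_R(A_j\mid B_{j-1})\big]\lesssim(\sigma(R)+o(1))\,\kappa .
\end{equation}

\subsubsection{Capacity of the spheres}

Let $Z_j=\Cp(A_j\mid B_{j-1})$, so that $Z_0=\kappa$.

\begin{lemma}\label{lem:mart}
For all $j\ge0$ and $\lambda\ge0$,
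\[
\E_p[Z_j]\le(p/p_c)^j\kappa,\qquad\E_p[e^{-\lambda Z_j}]\le\exp\big(-\lambda(1-j\lambda/2)\kappa\big).
\]
\end{lemma}

\begin{proof}
Condition on $\cF_j$. For a set $S$ of edges from $A_j$ to $\Z^d\setminus B_j$, let $f(S)=\Cp(S^+\mid B_j)$, where $S^+$ is the set of their outer endpoints. Then $Z_{j+1}=f(S)$ when $S$ is the set of those edges which are open. By \eqref{eq:markov}, for every $q$,
\[
\P_q(A_j\lr\infty\text{ off }B_{j-1})=\E_q\big[\P_q(S^+\lr\infty\text{ off }B_j)\big],
\]
where the expectation is over $S$. Dividing by $\theta(q)$ and letting $q\downarrow p_c$ gives $Z_j=\E_{p_c}[f]$.

The function $f$ is nondecreasing and submodular, with $f(\varnothing)=0$ and increments at most $1$. In particular it is self-bounding, that is $\sum_{e\in S}(f(S)-f(S\setminus e))\le f(S)$. Russo's formula then gives $q\,\partial_q\E_q[f]\le\E_q[f]$. So $Z_j\le\E_p[f]\le(p/p_c)Z_j$, which proves the first bound.

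A self-bounding function of independent variables with increments in $[0,1]$ satisfies the inequality $\log\E[e^{-\lambda f}]\le-(1-e^{-\lambda})\E[f]$, by \cite{BLM}. Thus
\[
\E_p[e^{-\lambda Z_{j+1}}\mid\cF_j]\le\exp\big(-(1-e^{-\lambda})Z_j\big).
\]
The second bound follows by iteration, since $\lambda-\lambda^2/2\le1-e^{-\lambda}\le\lambda$.
\end{proof}

\subsection{The formula for sparse sets}

Fix integers $R,k\ge1$ and $\gamma\in(0,1]$, and set
\begin{equation}\label{eq:par}
\ell=\lfloor1/\varepsilon\rfloor,\qquad n=(k+2)\ell,\qquad h=\gamma\ell^{-2},\qquad\eta=k^{-1/2}+e^{-\gamma\sqrt k}.
\end{equation}
Let $H(A\mid D)$ be the number of vertices joined to $A$ off $D$ by an open path of length at most $n$.

\begin{lemma}\label{lem:cells}
As $p\downarrow p_c$, uniformly over disjoint finite sets $A$ and $D$,
\begin{align}
c_p(A\mid D)&\le\theta\big(\Cp(A\mid D)+C\cE_R(A\mid D)+o(1)|A|\big),\label{eq:cellup}\\
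-\log\E_p[e^{-hH(A\mid D)}]&\ge\theta\big(\Cp(A\mid D)-C_k\cE_R(A\mid D)-(C\eta+o(1))|A|\big).\label{eq:celllow}
\end{align}
\end{lemma}

\begin{proof}
A uniformly shifted partition of $\Z^d$ into cubes of side $R$ separates $a$ from $b$ with probability at most $\|a-b\|_1/R$. We can therefore fix a partition such that
\begin{equation}\label{eq:sep}
\sum_{\substack{a\in A,\ b\in A\cup D\\ \text{in different cubes}}}G(a-b)\le\cE_R(A\mid D)=:\cE .
\end{equation}
Enumerate the cubes which meet $A$, and let $A^i$ and $D^i$ be the parts of $A$ and $D$ in the $i$-th one. Up to translation there are finitely many possible pairs $(A^i,D^i)$. So, uniformly in $i$,
\begin{equation}\label{eq:local}
P_i:=\P_p(A^i\lr\infty\text{ off }D^i)=\theta\big(\Cp(A^i\mid D^i)+o(1)\big).
\end{equation}
We also have
\begin{equation}\label{eq:add}
\Cp(A\mid D)\le\sum_i\Cp(A^i\mid D^i)\le\Cp(A\mid D)+C\cE .
\end{equation}
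The first inequality is a union bound. For the second, BK gives
\[
\Cp(A^i\mid D^i)\le\Cp(A^i\mid D)+\sum_{a\in A^i}\sum_{b\in D\setminus D^i}\tau(a-b).
\]
Moreover, Bonferroni's inequality and $\nu(a,a'\in\cC)\lesssim G(a-a')$ give $\sum_i\Cp(A^i\mid D)\le\Cp(A\mid D)+C\cE$.

\medskip\noindent\textit{Proof of \eqref{eq:cellup}.} By Harris' inequality, $c_p(A\mid D)\le-\sum_i\log(1-P_i)$. Since $P_i\le R^d\theta$, the claim follows from \eqref{eq:local} and \eqref{eq:add}.

\medskip\noindent\textit{Proof of \eqref{eq:celllow}.} Colour the vertices green with intensity $h$. By (P3), Lemma \ref{lem:vol} and \eqref{eq:thin},
\[
M:=\P_p(B_n(0)\text{ has a green vertex})\le\P_p(A_\ell(0)\ne\varnothing)+h\,\E_p|B_\ell(0)|\lesssim\theta .
\]
An \emph{$i$-path} is a self-avoiding lattice path of length at most $n$ which starts in $A^i$ and avoids $D$. It is \emph{present} if its edges are open and its last vertex is green. Let $E_i$ be the event that some $i$-path is present, so that $\E_p[e^{-hH(A\mid D)}]=\P(\bigcap_iE_i^c)$. Lemma \ref{lem:green} off $D^i$ with $t=\sqrt k$, followed by BK, gives
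\begin{equation}\label{eq:Ei}
\P(E_i)\ge P_i-C\eta\theta|A^i|-M\sum_{a\in A^i}\sum_{b\in D\setminus D^i}\tau_n(a-b).
\end{equation}

We now adapt the proof of Janson's inequality by Boppana and Spencer \cite{BS}. Fix $i$, let $N=\bigcap_{j<i}E_j^c$, and order the $i$-paths. For an $i$-path $\Gamma$, define two decreasing events.
\begin{itemize}
\item $N_\Gamma$: no earlier $i$-path is present, and no $j$-path with $j<i$ sharing a vertex with $\Gamma$ is present.
\item $N'_\Gamma$: no $j$-path with $j<i$ which is vertex-disjoint from $\Gamma$ is present.
\end{itemize}
Then $N_\Gamma\cap N_\Gamma'\subset N\subset N'_\Gamma$, and $N'_\Gamma$ is independent of the presence of $\Gamma$. Applying Harris' inequality conditionally on the presence of $\Gamma$, we get
\[
\P(\Gamma\text{ present},N_\Gamma,N_\Gamma')\ge\P(\Gamma\text{ present},N_\Gamma)\,\P(N).
\]
The events $\{\Gamma\text{ present}\}\cap N_\Gamma$ are disjoint. Their union contains $E_i\setminus O_i$, where $O_i$ is the event that a present $i$-path meets a present $j$-path with $j<i$. Summing over $\Gamma$ gives $\P(E_i\mid N)\ge\P(E_i)-\P(O_i)$, and hence
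\[
-\log\P\Big(\bigcap_iE_i^c\Big)\ge\sum_i\big(\P(E_i)-\P(O_i)\big).
\]
On $O_i$, stop the $j$-path at its first vertex on the $i$-path. Then BK and \eqref{eq:sep} give
\[
\sum_i\P(O_i)\le M\sum_{j<i}\sum_{a\in A^i,\,a'\in A^j}\tau_n*\tau_n(a-a')\le C_k\theta\cE .
\]
We conclude with \eqref{eq:sep}--\eqref{eq:Ei}.
\end{proof}

\subsection{Proof of the upper bound $c_p(K)\le(1+o(1))\theta\kappa$}

Let $\delta\le1/2$ and $m=\lfloor\delta/\varepsilon\rfloor$. By \eqref{eq:markov} and Jensen's inequality, $c_p(K)\le\E_p[c_p(A_j\mid B_{j-1})]$ for every $j$. Apply \eqref{eq:cellup} and Lemma \ref{lem:mart}, and average over $m<j\le2m$ using \eqref{eq:avg} with $\Q=\P_p$. This gives
\[
\limsup_{p\downarrow p_c}\frac{c_p(K)}{\theta\kappa}\le e^{C\delta}+C\sigma(R).
\]
Let $R\to\infty$ and $\delta\to0$. \qed

\subsection{Proof of the lower bound $c_p(K)\ge(1-o(1))\theta\kappa$}

Let $\Q_K=\P_p(\,\cdot\mid K\nlr\infty)$, which is a decreasing measure. We first bound the clusters of $K$ under $\Q_K$. To do so we count their contacts with the infinite cluster at a smaller parameter, as in \cite{Hu} and \cite{DERST}.

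\begin{lemma}\label{lem:finite}
If $\theta\le1/2$, then $\E_{\Q_K}[\Cp(\cC(K))]\le8\varepsilon^{-2}c_p(K)$.
\end{lemma}

\begin{proof}
Write the configuration as $\omega_0\cup\zeta$, where $\omega_0$ and $\zeta$ are independent percolations with parameters $p_0=p_c+\varepsilon/2$ and $s\ge\varepsilon/2$. Let $\cC^0$ be the set of vertices connected to infinity in $\omega_0$. Let $\Omega$ be the event that $K\cap\cC^0=\varnothing$ and that the set $W$ of vertices connected to $K$ off $\cC^0$, in $\omega_0\cup\zeta$, is finite. On $\Omega$, let $T$ be the number of edges between $W$ and $\cC^0$.

We have $K\nlr\infty$ if and only if $\Omega$ occurs and these $T$ edges are closed in $\zeta$. Neither $\cC^0$ nor $W$ depends on the values of $\zeta$ on edges touching $\cC^0$. Hence
\[
\E_{\Q_K}\big[(1-s)^{-T}\big]=e^{c_p(K)}\,\P(\Omega)\le e^{c_p(K)},
\]
and Jensen's inequality gives $\E_{\Q_K}[T]\le2c_p(K)/\varepsilon$.

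Given $\cC(K)=W$ with $W$ finite, $\omega_0$ is a Bernoulli percolation off $W$. Summing over the edges $xy$ with $x\in W$ and $y\notin W$, we get
\[
\E[T\mid\cC(K)=W]=\sum_{xy}\P_{p_0}(y\lr\infty\text{ off }W)\ge\frac12c_{p_0}(W)\ge\frac\varepsilon4\Cp(W).
\]
The first inequality uses Harris' inequality and $-\log(1-x)\le2x$ on $[0,1/2]$. The second is Theorem \ref{thm:vac}(iii).
\end{proof}

\begin{lemma}\label{lem:size}
There is $C=C(d)$ such that for every $L\ge1$, if $\varepsilon$ is small enough and $N=\lfloor L/\varepsilon\rfloor$, then $\E_{\Q_K}|B_N|\le C\kappa/\varepsilon$.
\end{lemma}

\begin{proof}
The point is that $C$ does not depend on $L$. Let $\ell=\lfloor1/\varepsilon\rfloor$, $W=B_N\setminus B_\ell$ and $y=\E_{\Q_K}|W|$. By \eqref{eq:V}, $\E_{\Q_K}|B_\ell|\lesssim\kappa/\varepsilon$.

Distinguishing paths shorter or longer than $\ell$, \eqref{eq:thin} gives $\tau_N\le C\tau+C_L\tau^{(\ell)}$. By dominated convergence, $\sum_xG(x)\,\tau_N*\tau_N(x)\le C$ for small $\varepsilon$. Lemma \ref{lem:energy} with $\delta=1$ then yields
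\[
\E_{\Q_K}\Big[\sum_{a,b\in W}G(a-b)\Big]\lesssim y+\kappa/\varepsilon .
\]
By Lemma \ref{lem:finite} and the upper bound already proved, $\E_{\Q_K}[\Cp(W)]\lesssim\kappa/\varepsilon$. By \eqref{eq:riesz}, $|W|^2\lesssim\Cp(W)\sum_{a,b\in W}G(a-b)$. Cauchy--Schwarz now gives $y^2\lesssim(\kappa/\varepsilon)(y+\kappa/\varepsilon)$, so $y\lesssim\kappa/\varepsilon$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:vac}(ii)]
Take the parameters \eqref{eq:par}, together with $\delta\le1/2$ and $m=\lfloor\delta/\varepsilon\rfloor$. Let $H=|B_{n+2m}|$ and $c^*=-\log\E_p[e^{-hH}]$. Since $e^{-c^*}\ge e^{-c_p(K)}\E_{\Q_K}[e^{-hH}]$, Jensen's inequality and Lemma \ref{lem:size} give
\begin{equation}\label{eq:low1}
c_p(K)\ge c^*-h\,\E_{\Q_K}[H]\ge c^*-C\gamma\theta\kappa .
\end{equation}

Let $\Q^*$ be the measure with density $e^{c^*-hH}$ with respect to $\P_p$. It is decreasing. For $m<j\le2m$, let $Y_j=-\log\E_p[e^{-hH}\mid\cF_j]$. The density of $\Q^*$ on $\cF_j$ is $e^{c^*-Y_j}$. So by Jensen's inequality and Lemma \ref{lem:mart},
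\[
\E_{\Q^*}[Y_j-\theta Z_j]\le\log\E_{\Q^*}[e^{Y_j-\theta Z_j}]=c^*+\log\E_p[e^{-\theta Z_j}]\le c^*-(1-C\delta)\theta\kappa .
\]
On the other hand $H\ge H(A_j\mid B_{j-1})$, so \eqref{eq:celllow} gives
\[
Y_j-\theta Z_j\ge-\theta\big(C_k\cE_R(A_j\mid B_{j-1})+(C\eta+o(1))|A_j|\big).
\]
Average over $j$ using \eqref{eq:avg} with $\Q=\Q^*$, and insert the result in \eqref{eq:low1}. We obtain
\[
\liminf_{p\downarrow p_c}\frac{c_p(K)}{\theta\kappa}\ge1-C(\gamma+\eta+\delta)-C_k\sigma(R).
\]
Let successively $R\to\infty$, $\delta\to0$, $k\to\infty$ and $\gamma\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vac}(i)]
Part (ii) holds for any choice of the sets $K_p$, so it holds uniformly over nonempty sets with $\Cp(K)\le\varepsilon^{-9/8}$. For these, (i) follows because $\sup_{x\ge0}|e^{-ax}-e^{-x}|\to0$ as $a\to1$. If $\Cp(K)>\varepsilon^{-9/8}$, both terms in (i) are at most $\exp(-c\varepsilon^{-1/8})$, by (iii) and (P2).
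\end{proof}

\section{The scaling limit}\label{sec:lim}

We now prove Theorem \ref{thm:lim} with $\beta=2/b$, where $b$ is the constant in (K). Recall that $\beta\theta r^{d-4}=1$. For $S\subset\Z^d$, let $X_S=\beta r^{-4}\sum_{x\in S}\delta_{x/r}$.

\subsection{Convergence of the measures}

\begin{lemma}\label{lem:mom}
As $p\downarrow p_c$, $\ \theta\,\nu[1-e^{-X_\cC(\varphi)}]\to\Psi(\varphi)$.
\end{lemma}

\begin{proof}
By \eqref{eq:far}, $S_{k+1}(z,x_1,\dots,x_k)/g_*(z)$ converges as $\|z\|\to\infty$. The limit $D_k(x_1,\dots,x_k)$ is obtained by deleting the edge to $z$, so it is a sum over rooted binary trees with $k$ labelled leaves, and $D_1=1$. By \eqref{eq:nu} and the tree-graph inequality, the ratio
\[
\nu(x_1,\dots,x_k\in\cC)\big/D_k(x_1,\dots,x_k)
\]
is bounded. By (K), it tends to $b^{k-1}$ as $\min_{i\ne j}\|x_i-x_j\|\to\infty$.

Each of these trees has $2k-1$ vertices, $2k-2$ edges and $2^{k-1}$ planar embeddings. Moreover, $r^{d-2}g_*(\lfloor rx\rfloor-\lfloor ry\rfloor)$ converges to $g(x-y)$ for $x\neq y$, and is bounded by $Cg(x-y)$. Writing the sums as integrals, dominated convergence gives
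\[
r^{-d-4(k-1)}\sum_{x_1,\dots,x_k}\nu(x_1,\dots,x_k\in\cC)\prod_i\varphi(x_i/r)\longrightarrow(b/2)^{k-1}k!\,\psi_k .
\]
With our choice of $\beta$ and $r$, this reads $\theta\,\nu[X_\cC(\varphi)^k]\to k!\,\psi_k$ for every $k\ge1$.

Since $\psi_k\le C_\varphi^k$, the method of moments applies. The finite measures $t\,\theta\,\nu(X_\cC(\varphi)\in dt)$ on $[0,\infty)$ converge weakly to a measure $\mu$ with moments $\int t^{k-1}d\mu=k!\,\psi_k$. Hence, for $\lambda>0$,
\[
\theta\,\nu[1-e^{-\lambda X_\cC(\varphi)}]\longrightarrow\int\frac{1-e^{-\lambda t}}t\,\mu(dt).
\]
The limit is analytic in $\lambda>0$, and by \eqref{eq:series} it equals $\Psi(\lambda\varphi)$ for small $\lambda$. The two functions therefore agree at $\lambda=1$.
\end{proof}

Colour each vertex $x$ green with intensity $\beta r^{-4}\varphi(x/r)$, and let $K_\varphi$ be the finite set of green vertices. Since Theorem \ref{thm:vac}(i) is uniform in $K$,
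\[
\E_p\big[e^{-X_{\cC_\infty}(\varphi)}\big]=\P(\cC_\infty\cap K_\varphi=\varnothing)=\E\big[e^{-\theta\Cp(K_\varphi)}\big]+o(1).
\]
The variable $\theta\Cp(K_\varphi)$ has mean $\theta\,\nu[1-e^{-X_\cC(\varphi)}]$. Changing the colour of one vertex changes the capacity by at most $1$, so by the Efron--Stein inequality its variance is at most $C_\varphi\theta^2r^{d-4}\to0$. Lemma \ref{lem:mom} then gives $\E_p[e^{-X_{\cC_\infty}(\varphi)}]\to e^{-\Psi(\varphi)}$ for every $\varphi$. This is the convergence in law of $X_{\cC_\infty}$ to $\cX$ for the vague topology.

\subsection{Convergence of the sets}

\begin{lemma}\label{lem:mass}
Let $F\subset\R^d$ be a closed ball and $\rho>0$, and suppose that $\varphi\ge1$ on the $2\rho$-neighbourhood of $F$. Then
\[
\lim_{\lambda\to\infty}\limsup_{p\downarrow p_c}\ \E_p\big[\mathbf 1\{\cC_\infty\cap rF\ne\varnothing\}\,e^{-\lambda X_{\cC_\infty}(\varphi)}\big]=0 .
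\]
\end{lemma}

\begin{proof}
In this proof the constants may depend on $F$ and $\rho$. Let $F_r=rF\cap\Z^d$ and $K=K_{\lambda\varphi}$. The expectation in the statement equals $\P(F_r\lr\infty,\ K\nlr\infty)$. Condition on $K$ and on the finite set $\cC(K)$, and apply \eqref{eq:markov} off $\cC(K)$ with a union bound. For every $j$, this gives
\[
\P(F_r\lr\infty,\ K\nlr\infty)\le\theta\sum_a\P\big(\dd(a,F_r)=j,\ a\nlr K\big).
\]
Fix $\eta\in(0,1)$ and let $\ell=\lfloor\eta r^2\rfloor$, so that $\ell=o(1/\varepsilon)$. Averaging over $3\ell<j\le4\ell$, we get
\begin{equation}\label{eq:mass}
\P(F_r\lr\infty,\ K\nlr\infty)\le\frac\theta\ell\sum_a\P\big(3\ell<\dd(a,F_r)\le4\ell,\ a\nlr K\big).
\end{equation}
By (P5) and \eqref{eq:thin} with $p'=p_c-1/\ell$,
\[
\P_p\big(B_{4\ell}(a)\not\subset a+U_s\big)\lesssim s^{-2}\exp\big(-cs/(r\sqrt\eta)\big).
\]
So the vertices $a$ at Euclidean distance at least $\rho r$ from $rF$ contribute $\lesssim r^{d-2}e^{-c/\sqrt\eta}$ to the sum in \eqref{eq:mass}. There are $O(r^d)$ other vertices, and they contribute the same amount on the event that $B_{4\ell}(a)$ leaves $a+U_{\rho r}$.

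In the remaining case, $A_{3\ell}(a)\ne\varnothing$, and $B_{3\ell}(a)$ has no green vertex although the intensity on it is at least $\lambda\beta r^{-4}$. We apply Lemma \ref{lem:green} with $k=1$. Since $\theta r^{d-4}$ is constant, for every $t>0$ and all small $\varepsilon$ the right-hand side of \eqref{eq:mass} is at most
\[
C\eta^{-1}e^{-c/\sqrt\eta}+C\eta^{-2}\big(t+e^{-c\lambda t\eta^2}\big).
\]
Let successively $\lambda\to\infty$, $t\to0$ and $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lim}]
The Fell topology is compact, so the pair $(X_{\cC_\infty},r^{-1}\cC_\infty)$ is tight. Let $(\cX,\mathcal S)$ be a subsequential limit. Since $X_{\cC_\infty}$ is carried by $r^{-1}\cC_\infty$, the support of $\cX$ is contained in $\mathcal S$.

Conversely, meeting the interior of $F$ is an open condition for the Fell topology. By Lemma \ref{lem:mass}, almost surely, if $\mathcal S$ meets the interior of $F$ then $\cX(\varphi)>0$. Apply this to every ball $F$ with rational center and radius, with $\varphi$ supported in the concentric ball of double radius. It follows that $\mathcal S$ is the support of $\cX$.
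\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The distance to the origin is continuous for the Fell topology, and $\P(\mathrm{dist}(0,\cI)\ge t)=\exp(-t^{d-4}\mathrm{SCap}(U_1))$. This gives the Weibull law. Comparing with Theorem \ref{thm:vac}(i), we get $\theta\Cp(U_r\cap\Z^d)\to\mathrm{SCap}(U_1)$. Since $\theta$ is continuous, $r$ takes all large values, and so $\Cp(U_R\cap\Z^d)\sim\mathsf cR^{d-4}$. The last claim now follows from Theorem \ref{thm:vac}(ii).
\end{proof}

\begin{thebibliography}{99}
\bibitem{AKN} M. Aizenman, H. Kesten, C. M. Newman. Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation. \emph{Comm. Math. Phys.} 111 (1987).
\bibitem{AN} M. Aizenman, C. M. Newman. Tree graph inequalities and critical behavior in percolation models. \emph{J. Stat. Phys.} 36 (1984).
\bibitem{ASS1} A. Asselah, B. Schapira, P. Sousi. Local times and capacity for transient branching random walks. Preprint (2023).
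\bibitem{ASS2} A. Asselah, B. Schapira, P. Sousi. Capacity in high dimensional percolation. Preprint (2025).
\bibitem{BDH} T. Bai, J.-F. Delmas, Y. Hu. Branching capacity and Brownian snake capacity. Preprint (2024).
\bibitem{BA} D. J. Barsky, M. Aizenman. Percolation critical exponents under the triangle condition. \emph{Ann. Probab.} 19 (1991).
\bibitem{BH} A. Blanc-Renaudie, T. Hutchcroft. Super-Brownian limits and the $k$-point function for high-dimensional percolation. Preprint (2026).
\bibitem{BS} R. Boppana, J. Spencer. A useful elementary correlation inequality. \emph{J. Combin. Theory Ser. A} 50 (1989).
\bibitem{BLM} S. Boucheron, G. Lugosi, P. Massart. A sharp concentration inequality with applications. \emph{Random Structures Algorithms} 16 (2000).
\bibitem{CCHS} S. Chatterjee, P. Chinmay, J. Hanson, P. Sosoe. Robust construction of the incipient infinite cluster in high dimensional critical percolation. Preprint (2025).
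\bibitem{CHS} S. Chatterjee, J. Hanson, P. Sosoe. Subcritical connectivity and some exact tail exponents in high dimensional percolation. \emph{Comm. Math. Phys.} 403 (2023).
\bibitem{DERST} S. Diskin, P. Easo, R. R. Radhakrishnan, B. Sudakov, V. Tassion. Supercritical sharpness of percolation. arXiv:2603.03257.
\bibitem{DT} H. Duminil-Copin, V. Tassion. A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model. \emph{Comm. Math. Phys.} 343 (2016).
\bibitem{FH} R. Fitzner, R. van der Hofstad. Mean-field behavior for nearest-neighbor percolation in $d>10$. \emph{Electron. J. Probab.} 22 (2017).
\bibitem{Ha} T. Hara. Decay of correlations in nearest-neighbor self-avoiding walk, percolation, lattice trees and animals. \emph{Ann. Probab.} 36 (2008).
\bibitem{HS} T. Hara, G. Slade. The scaling limit of the incipient infinite cluster in high-dimensional percolation. II. Integrated super-Brownian excursion. \emph{J. Math. Phys.} 41 (2000).
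\bibitem{Hu} T. Hutchcroft. Transience and anchored isoperimetric dimension of supercritical percolation clusters. \emph{Electron. J. Probab.} 28 (2023).
\bibitem{HMS} T. Hutchcroft, E. Michta, G. Slade. High-dimensional near-critical percolation and the torus plateau. \emph{Ann. Probab.} 51 (2023).
\bibitem{KN} G. Kozma, A. Nachmias. The Alexander--Orbach conjecture holds in high dimensions. \emph{Invent. Math.} 178 (2009).
\bibitem{LG} J.-F. Le Gall. \emph{Spatial branching processes, random snakes and partial differential equations.} Birkh\"auser (1999).
\bibitem{PZ} E. B. Procaccia, Y. Zhang. Connectivity properties of branching interlacements. \emph{ALEA} 16 (2019).
\bibitem{Sch} B. Schapira. Non triviality of the percolation threshold and Gumbel fluctuations for branching interlacements. arXiv:2504.07525.
\bibitem{Sz} A.-S. Sznitman. Vacant set of random interlacements and percolation. \emph{Ann. of Math.} 171 (2010).
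\bibitem{V} L. Vanhaelewyn. Multipoint connectivity in the branching interlacement process. arXiv:2605.09459.
\bibitem{Z} Q. Zhu. Branching interlacements and tree-indexed random walks in tori. Preprint (2018).
\end{thebibliography}

\end{document}
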